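\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lema}[theo]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\fin}{\quad_{\blacksquare}}

\title{A Liv\v sic type theorem for the smooth structure of Anosov flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We ask whether the periods of an Anosov flow determine it up to
smooth conjugacy. For transitive flows on $3$-manifolds we show that they do, apart from
three explicit families of exceptions, all of which occur. In particular, every
topological conjugacy is smooth when the flow is not orbit equivalent to an algebraic one.

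\section{Introduction}

An Anosov flow $\varphi$ on a closed manifold $M$, read on a system of transversals,
produces two cocycles. The return times take values in $\R$, and the Poincar\'e maps take
values in a group of germs of diffeomorphisms. A {\it conjugacy} from $\varphi$ to a
second flow $\tilde\varphi$ is a homeomorphism $h$ such that
\[
h\circ\varphi^t=\tilde\varphi^t\circ h\quad\textrm{for all } t\in\R.
\]
An orbit equivalence can be turned into a conjugacy only if corresponding periodic orbits
$\gamma$ have the same period $T(\gamma)$. For transitive flows, Liv\v sic \cite{Liv}
proved that this is the only obstruction. His theorem has been extended to cocycles of
matrices by Kalinin \cite{Kal}, of analytic germs by Navas and Ponce \cite{NP}, and of
diffeomorphisms by Kocsard and Potrie \cite{KP} and by Avila, Kocsard and Liu \cite{AKL}.
In all these results the base dynamics is given. Here we ask whether the periodic data of
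the {\it real} cocycle already determine the cocycle of {\it germs}, and hence the
dynamics itself. In other words, must $h$ be smooth?

In dimension three, a periodic orbit has two multipliers, with absolute values
$\mu(\gamma)>1>\lambda(\gamma)$. If $h$ is assumed to preserve them, then it is smooth
\cite{LM,dlL}. Without this assumption, smoothness was obtained by Feldman and Ornstein
\cite{FO} for pairs of contact flows, and by Gogolev and Rodriguez Hertz \cite{GRH} for
pairs of volume preserving flows other than suspensions with constant roof. The closest
result to ours is due to Gogolev, Leguil and Rodriguez Hertz \cite{GLRH}. They treat
dissipative flows outside certain exceptional cases, such as flows with a $C^1$ strong
distribution, and show that $h$ is either smooth or exchanges the two SRB measures. (See
also \cite{GS}, and \cite{GRH2} for higher dimensions.) We treat all transitive flows, and
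we determine what the exceptions and the exchange of SRB measures force.

\vspace{0.4cm}

\noindent{\bf Main Theorem.} {\em Let $h$ be a conjugacy between transitive $C^\infty$
Anosov flows $\varphi,\tilde\varphi$ on closed connected $3$-manifolds $M,\tilde M$. Then
$h$ is a $C^\infty$ diffeomorphism, unless one of the following holds:
\begin{enumerate}
\item[(i)] Both flows are suspensions with constant roof.
\item[(ii)] For each of the two flows, at least one strong foliation is $C^\infty$.
\item[(iii)] All four weak foliations are $C^\infty$, and there are $c_1,c_2\in\R$ and
$c\in H^1(M,\R)$ such that, for every periodic orbit $\gamma$,
\[
\tilde\mu(h\gamma)=\lambda(\gamma)^{-1},\quad \tilde\lambda(h\gamma)=\mu(\gamma)^{-1},\quad
T(\gamma)=c_1\log\mu(\gamma)+c_2\log\lambda(\gamma)+c(\gamma).
\]
\end{enumerate}}

\vspace{0.2cm}

Each of the three cases contains non-smooth conjugacies (see \S\ref{final}), although we
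do not claim that every flow as in (iii) admits one. The exceptions are confined to very
few manifolds:

\begin{coro}\label{nonalg}
Suppose that $\varphi$ is not orbit equivalent, up to finite covers, to a suspension or to
the geodesic flow of a hyperbolic surface. Then every conjugacy as above is $C^\infty$. In
particular, two $C^\infty$ Anosov flows on a closed hyperbolic $3$-manifold that are orbit
equivalent, with equal corresponding periods, are $C^\infty$ conjugate.
\end{coro}

For suspensions we obtain a Liv\v sic theorem over two different dynamics.

\begin{coro}\label{torus}
Let $f,\tilde f$ be $C^\infty$ Anosov diffeomorphisms of $\T^2$ conjugated by a
homeomorphism $h$. Let $\rho,\tilde\rho$ be $C^\infty$ functions with equal sums over
corresponding periodic orbits. Then either $\rho$ is cohomologous to a constant or $h$ is
a $C^\infty$ diffeomorphism.
\end{coro}

The case where $\rho$ and $\tilde\rho$ are the logarithms of the Jacobians should be
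compared with the Jacobian rigidity theorem of \cite{GLRH}.

The proof regards Liv\v sic's transfer function as a function on the graph of $h$. When
$h$ is not smooth, this graph is so irregular that a function on it has at most one Taylor
series in the variables of {\it both} manifolds. We show that the transfer function does
have such a series, and we extract invariant tensors from it. The interpolation argument
for this is modelled on Journ\'e's \cite{Jou}; see \cite{dlL,NT} for earlier versions on
Cantor sets. The connection and the curvature that we attach to a function of two points
are those used in optimal transport \cite{MTW,KM}. Using hyperbolicity to annihilate
components of an invariant curvature goes back to Kanai \cite{Kan}.

\subsection{A reminder on Anosov flows in dimension three}\label{reminder}

We keep the hypotheses of the Main Theorem. Smooth means $C^\infty$, and a family is
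{\it uniformly smooth} if it is bounded in every $C^k$ norm. Objects attached to
$\tilde\varphi$ carry a tilde. We write $X$ for the generator of $\varphi$, $E^u,E^s$ for
the strong distributions, and $W^u,W^s$ for the strong leaves. The strong and weak leaves
are uniformly smooth. In dimension three the weak distributions are $C^1$ \cite{Has}, so
that the splitting
\[
N:=TM/\R X=N^u\oplus N^s
\]
is $C^1$. The conjugacy is H\"older and maps strong leaves to strong leaves. We use it to
view $\tilde N$ as a bundle over $M$. We will need three classical theorems.

\begin{theo}[Liv\v sic, see \cite{Liv}]\label{livsic}
Let $g:M\to\R$ be H\"older. The equation $v\circ\varphi^t-v=\int_0^t g\circ\varphi^{t'}dt'$
has a continuous solution if the integrals of $g$ over periodic orbits vanish. A solution
that is measurable and defined almost everywhere for the measure of maximal entropy
coincides almost everywhere with a continuous one.
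\end{theo}

\begin{theo}[Journ\'e, see \cite{Jou}]\label{journe}
A function that is uniformly smooth along two transverse continuous foliations with
uniformly smooth leaves is smooth.
\end{theo}

\begin{theo}[see \cite{LM,dlL}]\label{lmm}
If $h$ preserves both multipliers of every periodic orbit, then it is a smooth
diffeomorphism.
\end{theo}

\begin{lema}\label{lines}
Let $\sigma$ be a continuous flow-invariant section of a tensor product $L$ of the line
bundles $N^u,N^s,\tilde N^u,\tilde N^s$ and their duals. Then $\sigma$ vanishes either
everywhere or nowhere. If the flow uniformly contracts or uniformly expands $L$, then
$\sigma=0$.
\end{lema}

\noindent{\it Proof.} The last claim holds because $\sigma$ is bounded. If
$\sigma\not\equiv0$, then $\{\sigma\neq0\}$ is open and invariant, hence of full measure
for the measure of maximal entropy. On this set, $\log|\sigma|$ solves a cohomological
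equation with H\"older data. By Theorem \ref{livsic}, $|\sigma|=e^v$ almost everywhere for
a continuous $v$. The measure has full support, so the equality holds everywhere. $\fin$

\begin{lema}\label{herman}
Let $f$ be a smooth Anosov diffeomorphism of $\T^2$ with smooth unstable foliation. Then
its stable periodic multipliers are those of its linear part. If the suspension of $f$
with a smooth roof $\rho$ has smooth strong unstable foliation, then $\rho$ is
cohomologous to a constant.
\end{lema}

\noindent{\it Proof.} The foliation is homeomorphic to a linear one with quadratic
irrational slope. Herman's theorem \cite{Her}, applied on a closed transversal, gives
smooth coordinates in which it is directed by a constant Diophantine vector $V$. The
transverse Lebesgue measure is its only invariant transverse measure up to scale. Hence
$f$ multiplies this measure by a constant, which is determined by the action on homology.
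This proves the first claim.

Write $Df\cdot V=gV$. Averaging along a long leaf shows that $\int g$ is the unstable
eigenvalue of the linear part, so $\int g\neq1$. The suspension is the quotient of
$\T^2\times\R$ by $(z,t)\mapsto(fz,t-\rho(z))$, and $E^u$ is spanned by $V+k\,\partial_t$
for a smooth function $k$ on $\T^2$. As $V$ is Diophantine, $k=k_0+Vv$ with $k_0$ constant
and $v$ smooth. Replacing $t$ by $t-v$ changes $\rho$ by a coboundary and makes $k=k_0$.
The invariance of $E^u$ now reads $k_0-V\rho=k_0g$. Integration gives $k_0=0$. Thus
$V\rho=0$ and $\rho$ is constant. $\fin$

\paragraph{Affine parameters.} For the rest of \S\ref{reminder} and in \S\ref{graph}, we
assume that the strong foliations are oriented and that $h$ respects these orientations.
In unit frames, $D\varphi^t$ acts on $E^u(q)$ by a factor $\mu_t(q)>0$. There are
diffeomorphisms $\Phi_q:\R\to W^u(q)$, depending continuously on $q$ in the $C^\infty$
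topology, such that $\Phi_q(0)=q$, the vector $\Phi_q'(0)$ is the unit frame,
\[
\varphi^t\Phi_q(x)=\Phi_{\varphi^tq}(\mu_t(q)x),
\]
and $\Phi_{q'}^{-1}\Phi_q$ is affine for $q'\in W^u(q)$ (see \cite{KK}). The increasing
homeomorphisms $h^u_q:=\tilde\Phi_{hq}^{-1}h\Phi_q$ depend continuously on $q$ and satisfy
\begin{equation}\label{scaling}
h^u_{\varphi^tq}(\mu_t(q)x)=\tilde\mu_t(hq)\,h^u_q(x).
\end{equation}
We define $h^s_q$ in the same way on stable leaves, and we put
\[
A_r:=\max_{|x|\le r}|h^u_q(x)|,\qquad B_r:=\max_{|y|\le r}|h^s_q(y)|.
\]
The constants in $\lesssim$ and $O(\cdot)$ may depend on degrees and orders, but never on
the points or on the scale $r$. If $\mu_t(q)r=1$, then $A_r$ is comparable to
$1/\tilde\mu_t(hq)$ by (\ref{scaling}). The rates of both flows are bounded above and
below, so there is $\theta\in(0,1)$ such that
\begin{equation}\label{holder}
(r/r')^{1/\theta}\lesssim A_r/A_{r'}\lesssim(r/r')^\theta\qquad(0<r\le r'\le1),
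\end{equation}
and likewise for $B_r$. For a polynomial $P$, let $\|P\|$ be the largest modulus of its
coefficients.

\begin{lema}\label{dichotomy}
Either all the maps $h^u_q$ are linear, or for every $D$, all $q$ and $r\le 1$, and all
polynomials $P$ in two variables of degree at most $D$,
\begin{equation}\label{remez}
\|P\|\lesssim\sup_{|x|\le r}\big|P\big(x/r,\,h^u_q(x)/A_r\big)\big|.
\end{equation}
\end{lema}

\noindent{\it Proof.} By (\ref{scaling}) it suffices to consider $r=1$. If (\ref{remez})
fails, compactness gives a point $q$ and a nonzero polynomial that vanishes on the graph
of $h^u_q$ over $[-1,1]$. Then $h^u_q$ is analytic, with nonzero derivative, on some
subinterval. Points with dense forward orbit form a dense union of weak stable leaves, so
the corresponding arc of $W^u(q)$ contains such a point $q'$. The map $h^u_{q'}$ has a
nonzero derivative at $0$. Hence, as $t\to+\infty$,
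\[
\frac{h^u_{\varphi^tq'}(x)}{h^u_{\varphi^tq'}(1)}
=\frac{h^u_{q'}(x/\mu_t(q'))}{h^u_{q'}(1/\mu_t(q'))}\longrightarrow x.
\]
By density and continuity, $h^u_p(x)=h^u_p(1)\,x$ for every $p\in M$. $\fin$

\vspace{0.2cm}

We call the unstable direction {\it linear} in the first case and {\it wild} in the
second. The same dichotomy holds for the stable direction. It is unchanged if $h$ is
replaced by $h^{-1}$.

\subsection{The graph of a conjugacy}\label{graph}

A {\it chart} is a smooth flow box with coordinates $(z,t)\in\R^2\times\R$ in which
$X=\partial_t$. In a pair of charts for the two flows,
\[
h(z,t)=(H(z),\,t+w(z)).
\]
We write $\tilde z=H(z)$, and we regard functions of $z$ as functions on the graph
$\cG\subset\R^4$ of $H$. Changes of charts have the form $(F(z),t+\rho(z))$ and
$(\tilde F(\tilde z),\tilde t+\tilde\rho(\tilde z))$. They replace $w$ by
\begin{equation}\label{change}
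w-\rho(z)+\tilde\rho(\tilde z).
\end{equation}
When $F$ and $\tilde F$ are Poincar\'e maps, this is the cohomological equation between
the return times, and $w$ is its solution.

\paragraph{Adapted charts.} Fix a uniformly smooth family of charts, one centered at each
$q\in M$, in which $z=(u,s)$ and the affine parametrizations of $W^u(q)$ and $W^s(q)$ are
$x\mapsto(x,0,0)$ and $y\mapsto(0,y,0)$. Do the same on $\tilde M$, and use the pair of
charts centered at $q$ and $hq$. Put $\tilde x:=h^u_q(x)$ and $\tilde y:=h^s_q(y)$.

The strong unstable leaf through $(0,y,0)$ is a uniformly smooth curve
$u\mapsto(u,S_y(u),\tau_y(u))$. We call its projection to the $z$-plane an {\it unstable
curve}. Since $h$ preserves strong leaves, along this curve we have
\begin{equation}\label{leaf}
s=S_y(u),\qquad\tilde s=\tilde S_{\tilde y}(\tilde u),\qquad
w=\tilde\tau_{\tilde y}(\tilde u)-\tau_y(u).
\end{equation}
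Analogous formulas hold along stable curves. Let $z(x,y)$ be the point where the stable
curve through $(x,0)$ meets the unstable curve through $(0,y)$, and let
\[
R_r:=\{z(x,y):|x|,|y|\le r\}.
\]
The weak distributions are Lipschitz and the axes are leaves. By Gronwall's inequality, at
the point $z(x,y)$ we have
\begin{equation}\label{product}
|u-x|+|s-y|\lesssim|x||y|,\qquad
|\tilde u-\tilde x|+|\tilde s-\tilde y|\lesssim|\tilde x||\tilde y|.
\end{equation}

In the rest of this subsection, the unstable direction is wild. We set
$Z:=(u,\tilde u,s,\tilde s)$ if the stable direction is wild too, and $Z:=(u,\tilde u,s)$
if it is linear. On $R_r$ we use the rescaled variables
\[
\bu:=\Big(\frac ur,\frac{\tilde u}{A_r}\Big),\quad
\bs:=\Big(\frac sr,\frac{\tilde s}{B_r}\Big),\quad
\bx:=\Big(\frac xr,\frac{\tilde x}{A_r}\Big),\quad
\by:=\Big(\frac yr,\frac{\tilde y}{B_r}\Big),
\]
omitting the second entries of $\bs$ and $\by$ if the stable direction is linear. By
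(\ref{holder}) and (\ref{product}),
\begin{equation}\label{near}
|\bu-\bx|+|\bs-\by|\lesssim r^\theta.
\end{equation}
Inequality (\ref{remez}) holds for polynomials in $\bx$ and for polynomials in $\by$ (it
is trivial if $\by=y/r$). Hence it holds for polynomials in $(\bx,\by)$. By (\ref{near}),
once $r$ is small in terms of the degree,
\begin{equation}\label{remez2}
\|P\|\lesssim\sup_{R_r}|P(\bu,\bs)|.
\end{equation}
In the same way, (\ref{remez2}) holds for polynomials in $\bu$ on each single unstable
curve of $R_r$, and for polynomials in $\bs$ on each single stable curve.

Let $g(Z)$ belong to a uniformly smooth family. Applying (\ref{remez2}) to a Taylor
polynomial of $g$ of high degree, and using (\ref{holder}), we get for every multi-index
$m$
\begin{equation}\label{small}
|g|\lesssim r^n\textrm{ on }R_r\quad\Longrightarrow\quad
|\partial^mg(0)|\lesssim r^{\,n-|m|/\theta}.
\end{equation}
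The same is true for a function $g(u,\tilde u)$ that is $O(r^n)$ on a single unstable
curve of $R_r$.

\paragraph{An iterative procedure.} Call a function $v$ of $z$, defined in each pair of
adapted charts, {\it admissible} if it is a uniformly smooth function of $(u,\tilde u)$
along unstable curves, and a uniformly smooth function of the remaining entries of $Z$
along stable curves. By (\ref{leaf}), the functions $w,u,\tilde u,s,\tilde s$ are
admissible. Here we use that, when the stable direction is linear, $\tilde s$ is a
uniformly smooth function of $s$ along stable curves.

\begin{lema}\label{taylor}
Let $v$ be admissible. For every $n$ and $q$ there is a polynomial $P$, with degree and
coefficients bounded independently of $q$, such that $|v-P(Z)|\lesssim|z|^n$ near $z=0$.
\end{lema}

\noindent{\it Proof.} We first work at one scale. We claim that for each
$\ell\in\{0,\theta,2\theta,\dots\}$ and all small $r$, there is a polynomial $P$, with
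bounded coefficients and with degree bounded in terms of $\ell$, such that
\[
g:=v-P(\bu,\bs)=O(r^\ell)\quad\textrm{on }R_r.
\]
For $\ell=0$ take $P=0$. Assume the claim for $\ell$. Along an unstable curve, $v$ and the
entries of $\bs$ agree up to $O(r^{\ell+\theta})$ with their Taylor polynomials in
$(u,\tilde u)$ of a fixed large degree. Indeed, $|u|,|\tilde u|\lesssim r^\theta$ and the
rescaling factors are $O(r^{-1/\theta})$. Therefore $g=Q_y(\bu)+O(r^{\ell+\theta})$ on this
curve, where the degree of $Q_y$ is at most some $D=D(\ell)$. The one-curve version of
(\ref{remez2}) gives $\|Q_y\|\lesssim r^\ell$, so by (\ref{near}) we may replace $\bu$ by
$\bx$. Arguing likewise on stable curves, we obtain
\[
g(z(x,y))=Q_y(\bx)+O(r^{\ell+\theta})=Q'_x(\by)+O(r^{\ell+\theta}),
\qquad\|Q'_x\|\lesssim r^\ell.
\]
Choose nodes $x_j\in[-r,r]$ that maximize the absolute value of the interpolation
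determinant for polynomials in $\bx$ of degree at most $D$. This determinant is nonzero by
(\ref{remez}). The associated Lagrange polynomials satisfy $|L_j(\bx)|\le1$ for $|x|\le r$
by Cramer's rule, so $\|L_j\|\lesssim1$ by (\ref{remez}). Interpolating $Q_y$, we find
\[
g(z(x,y))=\sum_jg(z(x_j,y))L_j(\bx)+O(r^{\ell+\theta})
=\sum_jQ'_{x_j}(\by)L_j(\bx)+O(r^{\ell+\theta}).
\]
The last sum is a polynomial in $(\bx,\by)$ of norm $O(r^\ell)$. By (\ref{near}), we may
evaluate it at $(\bu,\bs)$ instead. Adding it to $P$ proves the claim for $\ell+\theta$.

We now compare scales. Fix $k$ with $\theta(k+1)\ge n$, and fix
$\ell>\theta(k+1)+k/\theta$. For $r=2^{-j}r_0$, write the polynomial given by the claim as
$\sum_mc_m(r)Z^m$. Let $\epsilon_m(r)$ be the value of $Z^m$ at $(r,A_r,r,B_r)$, the last
entry being omitted if $Z$ has three. By (\ref{remez2}),
\[
|c_m(r)-c_m(2r)|\lesssim r^\ell/\epsilon_m(r).
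\]
If $|m|\le k$, then $\epsilon_m(r)\gtrsim r^{k/\theta}$. Hence $c_m(r)$ converges to a
bounded limit $c_m$, with error $O(r^{\ell-k/\theta})$. If $|m|>k$, then summing over the
dyadic scales $r'\in[r,r_0]$ and using (\ref{holder}) gives
\[
|c_m(r)|\,\epsilon_m(r)\lesssim\sum_{r'}(r')^\ell(r/r')^{\theta(k+1)}
\lesssim r^{\theta(k+1)}.
\]
Thus $v=\sum_{|m|\le k}c_mZ^m+O(r^n)$ on $R_r$ for every small $r$. $\fin$

\paragraph{Calculus on the graph.} Let $\cA$ be the algebra of functions on open pieces of
$\cG$ that are locally restrictions of smooth functions of $(z,\tilde z)$. Indices
$i,j,k,l$ will refer to $z$, and indices $a,b$ to $\tilde z$. Repeated indices are summed.

\begin{lema}\label{calculus}
Suppose that both directions are wild.
\begin{enumerate}
\item The partial derivatives $\partial_i,\partial_a$ are well defined on $\cA$.
\item The function $w$ belongs to $\cA$.
\item If $g\in\cA$ and $\partial_ag=0$ for both values of $a$, then $g$ is a smooth
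function of $z$, and its ordinary partial derivatives are the $\partial_ig$.
\end{enumerate}
\end{lema}

\noindent{\it Proof.} Work on a compact piece of $\cG$ in a fixed pair of charts. The
changes to adapted charts are uniformly smooth, so (\ref{small}) is available at every
point $\zeta\in\cG$. Letting $r\to0$, we see that a smooth function vanishing on $\cG$ has
all its derivatives equal to zero on $\cG$. This is the first claim.

By Lemma \ref{taylor} and (\ref{change}), for every $n$ there is a uniformly smooth family
of functions $P^n_\zeta(z,\tilde z)$ with $|w-P^n_\zeta|\lesssim|z-z_\zeta|^n$ on $\cG$
near $\zeta$. By (\ref{small}), the number $w_m(\zeta):=\partial^mP^n_\zeta(\zeta)$ does
not depend on $n>|m|/\theta$. Given nearby points $\zeta,\zeta'$, apply (\ref{small}) at
$\zeta'$ to $P^n_\zeta-P^n_{\zeta'}$, with $r=|z_\zeta-z_{\zeta'}|\le|\zeta-\zeta'|$. This
yields
\[
w_m(\zeta')=\partial^mP^n_\zeta(\zeta')+O(|\zeta-\zeta'|^{\,n-|m|/\theta}).
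\]
Expanding $\partial^mP^n_\zeta$ at $\zeta$ and taking $n$ large, we obtain for every $p$
\[
w_m(\zeta')=\sum_{|m'|\le p}w_{m+m'}(\zeta)\frac{(\zeta'-\zeta)^{m'}}{m'!}
+O(|\zeta-\zeta'|^{p+1}).
\]
The second claim follows from Whitney's extension theorem \cite{Whi}.

In the third claim, every derivative of $g$ involving $\tilde z$ vanishes on $\cG$, by the
first claim. Since $H$ is H\"older, Taylor's formula of high order gives
$g(z')=g(z)+\partial_ig(z)(z'-z)^i+O(|z'-z|^2)$. So $g$ is $C^1$ in $z$. Its derivatives
$\partial_ig$ satisfy the same hypothesis, and we conclude by induction. $\fin$

\subsection{Proof of the Main Theorem}

\paragraph{A first reduction.} We pass to a connected finite regular cover on which the
strong foliations are oriented. The conjugacy lifts, and the lifted flows are transitive
because their periodic points are dense. The smoothness assertions are local, and the
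class $c$ in (iii) descends after averaging over the deck group.

For (i), we will show that the form $\alpha$ defined by $\alpha(X)=1$ and
$\ker\alpha=E^u\oplus E^s$ is smooth and closed, which is also a local property. This
suffices (compare \cite{Pla}). Indeed, a nearby closed form with rational periods gives a
global section. The section is a torus with Anosov return map, so $b_1(M)=1$. Then
$\alpha$ itself defines a fibration over the circle, with constant return time.

If both directions are linear, then $h$ and $h^{-1}$ are uniformly smooth along strong
stable leaves and along weak unstable leaves. They are smooth by Theorem \ref{journe}. It
remains to treat the cases with one or two wild directions.

\paragraph{One wild direction.} Reversing time if necessary, assume that the unstable
direction is wild and the stable one is linear. Let $P(u,\tilde u,s)$ and
$Q(u,\tilde u,s)$ be the polynomials that Lemma \ref{taylor} provides for $\tilde s$ and
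$w$, with $n$ large. Fix a small $y\neq0$ and take $r=|y|$. By (\ref{leaf}), the uniformly
smooth functions
\[
\tilde S_{\tilde y}(\tilde u)-P(u,\tilde u,S_y(u)),\qquad
\tilde\tau_{\tilde y}(\tilde u)-\tau_y(u)-Q(u,\tilde u,S_y(u))
\]
are $O(r^n)$ on the unstable curve of $R_r$ through $(0,y)$. Apply the one-curve version
of (\ref{small}) to their derivatives in $u$. With the derivatives of $P$ and $Q$
evaluated at $(0,0,y)$, we get
\[
P_u+P_s\,S_y'(0)=O(|y|^{n-1/\theta}),\qquad
\tau_y'(0)+Q_u+Q_s\,S_y'(0)=O(|y|^{n-1/\theta}).
\]
The number $P_s(0,0,0)$ is the slope of $h^s_q$, which is bounded away from zero. Hence
the vector $(1,S'_y(0),\tau'_y(0))$, which spans $E^u$ along $W^s(q)$, has Taylor
expansions of every order at $y=0$, with constants uniform in $q$. By the converse of
Taylor's theorem, $E^u$ is uniformly smooth along strong stable leaves. It is always
uniformly smooth along weak unstable leaves, so it is smooth by Theorem \ref{journe}. The
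same argument applies to $\tilde E^u$, and (ii) holds.

\paragraph{Two wild directions.} From now on Lemma \ref{calculus} applies, and subscripts
on $w$ denote its derivatives in $\cA$. Exchanging the two flows preserves $\cA$ and
replaces $w$ by $-w$, so every conclusion below has a counterpart for $\tilde\varphi$.

Call a continuous tensor in the indices $i,j,\dots,a,b,\dots$ {\it natural} if it obeys
the tensor rule under all changes of charts. It does not depend on $t$, so it defines a
flow-invariant section over $M$, and Lemma \ref{lines} applies to its components. For
example, suppose that a line field $L\in\{N^u,N^s\}$ is locally spanned by a vector $e$
with coefficients in $\cA$. Then $\partial_ae$ modulo $L$ defines a natural section
\[
\tilde\partial L\quad\textrm{of}\quad\tilde N^*\otimes L^*\otimes(N/L).
\]
If $\tilde\partial L=0$, then the slope of $L$ is smooth by Lemma \ref{calculus}, and so
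is the corresponding weak foliation.

By (\ref{change}), the form $dt+w_i\,dz^i$ does not depend on the charts. It is continuous
and invariant, so it vanishes on $E^u\oplus E^s$. Therefore
\[
\alpha=dt+w_i\,dz^i.
\]
Again by (\ref{change}), the mixed Hessian $\Omega:=(w_{ia})$ is a natural section of
$N^*\otimes\tilde N^*$. By Lemma \ref{lines}, it vanishes on $N^u\otimes\tilde N^u$ and on
$N^s\otimes\tilde N^s$. Each of its restrictions to $N^u\otimes\tilde N^s$ and
$N^s\otimes\tilde N^u$ vanishes everywhere or nowhere. So $\Omega$ has constant rank.

\vspace{0.1cm}

\noindent{\it Rank zero.} The $w_i$ are smooth functions of $z$ by Lemma \ref{calculus},
and $w_{ij}=w_{ji}$. Thus $\alpha$ is smooth and closed, and (i) holds.

\vspace{0.1cm}

\noindent{\it Rank one.} Reversing time if necessary, the two kernels of $\Omega$ are
$N^s$ and $\tilde N^u$. In particular, $N^s$ is spanned by a vector $e$ with coefficients
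in $\cA$. The component of $\tilde\partial N^s$ along $\tilde N^s$ lies in the expanded
bundle $\tilde N^{s*}\otimes N^{s*}\otimes N^u$, so it vanishes. Differentiating
$w_{ia}e^i=0$ gives $w_{ia}\partial_be^i=-w_{iab}e^i$, which is symmetric in $a,b$. For
$\xi\in\tilde N^u$ and $\eta\in\tilde N^s$, we deduce that
\[
\Omega(\partial_\xi e,\eta)=\Omega(\partial_\eta e,\xi)=0.
\]
Hence $\partial_\xi e\in N^s$. So $\tilde\partial N^s=0$, and we may take $e$ to be a
smooth function of $z$. Then $\partial_a(w_ie^i)=w_{ia}e^i=0$, so $w_ie^i$ is smooth as
well. Thus $E^s$, which is spanned by $e-(w_ie^i)\partial_t$, is smooth. By symmetry
$\tilde E^u$ is smooth, and (ii) holds.

\paragraph{A connection and its curvature.} There remains the case where $\Omega$ has rank
two. Then $\Omega$ identifies $\tilde N^*$ with $N$ invariantly, and on periodic orbits
\begin{equation}\label{swap}
\tilde\mu=\lambda^{-1},\qquad\tilde\lambda=\mu^{-1}.
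\end{equation}
We record that
\begin{equation}\label{dissip}
\mu(\gamma)\lambda(\gamma)\neq1\quad\textrm{for some periodic orbit }\gamma.
\end{equation}
Otherwise $h$ would preserve the multipliers and be smooth by Theorem \ref{lmm}. A smooth
$h$ has linear directions, by the proof of Lemma \ref{dichotomy}.

Define $\Gamma^k_{ij}\in\cA$ by
\[
w_{ka}\Gamma^k_{ij}=w_{ija}.
\]
These are the Christoffel symbols for which the functions $w_a(\cdot,\tilde z)$ are affine
coordinates. They transform as a connection under changes of $z$. They are unaffected by
changes of $\tilde z$ and by (\ref{change}). Thus they define a continuous invariant
connection $\nabla$ on $N$, and $\partial_a\Gamma^k_{ij}$ is a natural tensor. Write
\[
\partial_a\Gamma^k_{ij}=R^{kl}_{ij}\,w_{la}.
\]
The expression $w_{kb}\,\partial_a\Gamma^k_{ij}=w_{ijab}-w_{kab}\Gamma^k_{ij}$ is symmetric
in $i,j$ and in $a,b$. So $R$ is a natural section of $S^2N^*\otimes S^2N$, with
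coefficients in $\cA$. In a frame adapted to $N^u\oplus N^s$, all components other than
\[
k_1:=R^{uu}_{uu},\qquad k_2:=R^{ss}_{ss},\qquad k_3:=R^{us}_{us}
\]
(and those equal to $k_3$ by symmetry) lie in nonzero powers of $N^u\otimes N^{s*}$, and
hence vanish. The $k_j$ are continuous invariant functions, so they are constant.

\begin{lema}\label{alternative}
Either both weak foliations of $\varphi$ are smooth, or $k_1=k_2=2k_3\neq0$.
\end{lema}

\noindent{\it Proof.} The endomorphism $R^{kj}_{ij}$ has eigenvalue $k_1+k_3$ on $N^u$ and
$k_2+k_3$ on $N^s$. If $k_1\neq k_2$, these two lines therefore have slopes in $\cA$.

Next, for $v=(v^1,v^2)$ put $v^\perp=(v^2,-v^1)$. The quartic form
$R^{kl}_{ij}v^iv^jv^\perp_kv^\perp_l$ has coefficients in $\cA$. In an adapted frame it is
a nonzero multiple of $(k_1+k_2-4k_3)(v^uv^s)^2$. If $k_1+k_2\neq4k_3$, then the slopes of
$N^u$ and $N^s$ are double roots of this quartic, hence simple roots of its derivative.
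They belong to $\cA$ by the implicit function theorem.

In either of these cases, $\tilde\partial N^u$ is a natural section of
\[
N\otimes N^{u*}\otimes N^s=N^s\oplus(N^s\otimes N^s\otimes N^{u*}).
\]
This bundle is contracted, so $\tilde\partial N^u=0$. Likewise $\tilde\partial N^s=0$, and
both weak foliations are smooth.

Otherwise $k_1=k_2=2k_3$. Suppose that they vanish. Then $\Gamma$ is a smooth function of
$z$. The covariant derivative of the $C^1$ line field $N^u$ is a natural section of the
contracted bundle $N^*\otimes N^{u*}\otimes N^s$, so it is zero. The slope $p$ of $N^u$
thus solves a system $\partial p/\partial z^i=G_i(z,p)$ with smooth $G_i$, and is smooth.
The same argument applies to $N^s$. $\fin$

\vspace{0.2cm}

Choose global $C^1$ sections $e_u,e_s$ spanning $N^u,N^s$, with dual frame $e^u,e^s$, and
consider the continuous $1$-forms on $M$
\[
\omega^u:=e^u(\nabla e_u),\qquad\omega^s:=e^s(\nabla e_s).
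\]
Another choice of frame changes them by differentials of $C^1$ functions. The flow is
parallel for $\nabla$. Hence the averages of $\omega^u(X)$ and $\omega^s(X)$ for an
invariant probability $m$ are $-\chi^u(m)$ and $-\chi^s(m)$, where $\chi^u>0>\chi^s$ are
the average Lyapunov exponents.

\begin{lema}\label{projective}
The case $k_1=k_2=2k_3\neq0$ does not occur.
\end{lema}

\noindent{\it Proof.} Put $\kappa:=k_3$. Then
$R^{kl}_{ij}=\kappa(\delta^k_i\delta^l_j+\delta^k_j\delta^l_i)$. By Lemma \ref{calculus},
\begin{equation}\label{gamma}
\Gamma^k_{ij}=\hat\Gamma^k_{ij}+\kappa(\delta^k_iw_j+\delta^k_jw_i),
\end{equation}
where $\hat\Gamma$ is a smooth function of $z$. Taking traces gives
$\hat\Gamma^j_{ij}=\partial_i(\log|\det\Omega|-3\kappa w)$, so the form
$\hat\Gamma^j_{ij}dz^i$ is closed. Consequently, the global form
\[
\psi:=\omega^u+\omega^s-3\kappa\alpha
=d\log|\det(e_u,e_s)|+\hat\Gamma^j_{ij}dz^i-3\kappa\,dt
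\]
is the sum of a smooth closed form and the differential of a $C^1$ function. For every
invariant probability $m$,
\begin{equation}\label{average}
\int\psi(X)\,dm=-\chi^u(m)-\chi^s(m)-3\kappa.
\end{equation}
We will show that the left side vanishes for both SRB measures.

Let us compute $d(2\omega^u-\omega^s)$ in the sense of distributions. In a chart, we may
use a $C^1$ frame that does not depend on $t$. Put $\beta^u:=(w_ie_u^i)\,e^u$ and
$\beta^s:=(w_ie_s^i)\,e^s$, so that $w_i\,dz^i=\beta^u+\beta^s$. By (\ref{gamma}),
\[
\omega^u=\hat\omega^u+\kappa(2\beta^u+\beta^s),\qquad
\omega^s=\hat\omega^s+\kappa(\beta^u+2\beta^s),
\]
where $\hat\omega^u,\hat\omega^s$ are defined using $\hat\Gamma$ in place of $\Gamma$.
These two forms are sums of terms $g\,dg'$ with $g,g'$ of class $C^1$, so their exterior
derivatives are continuous. Thus $d(2\omega^u-\omega^s)-3\kappa\,d\beta^u$ is continuous.

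Take $C^1$ coordinates $(x,y)$ on the $z$-plane in which the unstable curves are
horizontal and the stable curves are vertical, and likewise $(\tilde x,\tilde y)$, all
compatible with the orientations. Then $H(x,y)=(\tilde x(x),\tilde y(y))$, where both
functions are continuous and increasing. Replace these two functions by mollifications,
compute $d\beta^u$ using a smooth extension of $w$, and pass to the limit. As $e^u$ is a
multiple of $dx$, the derivative of $\tilde x$ does not contribute. The remaining terms
converge uniformly, except for the one containing the derivative of $\tilde y$. That term
converges weakly to
\[
\nu:=\Omega(\partial_x,\partial_{\tilde y})\;d\tilde y\wedge dx,
\]
where $d\tilde y$ is the Stieltjes measure of $\tilde y(y)$. We conclude that
\[
d(2\omega^u-\omega^s)=3\kappa\,\nu+\Xi,
\]
where $\Xi$ is a continuous $2$-form in $z$. The transverse measure $\nu$ does not depend
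on the coordinates, and neither does the left side. So $\Xi$ is a natural section of
$N^{u*}\otimes N^{s*}$. It vanishes by (\ref{dissip}) and Lemma \ref{lines}. As
$\kappa\neq0$, the current $\nu$ is exact.

The coefficient $\Omega(\partial_x,\partial_{\tilde y})$ never vanishes and has constant
sign. Hence $dt\wedge\nu$ is a nonzero multiple of an invariant probability $m^+$, whose
conditional measures on unstable leaves are absolutely continuous. Exactness gives
$\int\psi_0(X)\,dm^+=0$ for every smooth closed form $\psi_0$. Differentials of $C^1$
functions contribute nothing, by invariance. So (\ref{average}) yields
\[
\chi^u(m^+)+\chi^s(m^+)=-3\kappa.
\]
The entropy of $m^+$ equals $\chi^u(m^+)$ by the entropy formula \cite{LS}. It is at most
$-\chi^s(m^+)$ by Ruelle's inequality \cite{Rue} for the reversed flow. Therefore
$\kappa\ge0$.

The same computation with $2\omega^s-\omega^u$ gives an invariant probability $m^-$ with
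absolutely continuous conditional measures on stable leaves, and with
$\chi^u(m^-)+\chi^s(m^-)=-3\kappa$. This time the sum of the exponents is nonnegative, so
$\kappa\le0$. This contradicts $\kappa\neq0$. $\fin$

\paragraph{The periods.} By the last two lemmas and by symmetry, all four weak foliations
are smooth. In view of (\ref{swap}), only the formula for $T(\gamma)$ is left to prove.

Use smooth charts in which the weak foliations are given by the coordinates $u,s$ and
$\tilde u,\tilde s$. Then $w_{u\tilde u}=w_{s\tilde s}=0$ in $\cA$. Hence
$G_1:=\log|w_{u\tilde s}|$ has zero derivatives in $s$ and $\tilde u$, while
$G_2:=\log|w_{s\tilde u}|$ has zero derivatives in $u$ and $\tilde s$. The only
Christoffel symbols that can be nonzero are $\Gamma^u_{uu}=\partial_uG_1$ and
$\Gamma^s_{ss}=\partial_sG_2$. Up to differentials of $C^1$ functions, we therefore have
$\omega^u=\partial_iG_1\,dz^i$ and $\omega^s=\partial_iG_2\,dz^i$. Moreover,
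\[
\partial_u\partial_{\tilde s}G_1=k_1w_{u\tilde s},\qquad
\partial_s\partial_{\tilde u}G_2=k_2w_{s\tilde u}.
\]
If $k_1=0$, the mixed Hessian of $G_1$ vanishes, so $\omega^u$ is closed by Lemma
\ref{calculus}. As $\omega^u(X)$ has negative average for every invariant probability, the
flow has a global section \cite{Sch}. Its return map is an Anosov diffeomorphism of $\T^2$
with smooth foliations. Lemma \ref{herman}, applied to this map and to its inverse,
contradicts (\ref{dissip}). Thus $k_1\neq0$, and likewise $k_2\neq0$.

The mixed Hessian of $G_1/k_1+G_2/k_2-w$ vanishes, so the form
$\omega^u/k_1+\omega^s/k_2-\alpha$ is closed. Its integral over a periodic orbit $\gamma$
is
\[
-k_1^{-1}\log\mu(\gamma)-k_2^{-1}\log\lambda(\gamma)-T(\gamma).
\]
This gives (iii) and completes the proof of the Main Theorem. $\fin$

\subsection{The corollaries and the exceptional cases}\label{final}

\noindent{\it Proof of Corollary \ref{nonalg}.} In cases (ii) and (iii), the flow
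$\varphi$ has a smooth weak foliation. By Ghys \cite{Gh93}, a smooth weak foliation is
transversely projective. By Barbot \cite{Bar}, an Anosov flow on a closed $3$-manifold
with a transversely projective weak foliation is orbit equivalent, up to finite covers, to
a suspension or a geodesic flow. So none of (i)--(iii) can hold. A closed hyperbolic
$3$-manifold carries no flow of these two types, and its Anosov flows are transitive
\cite{Bru}. Theorem \ref{livsic} provides the conjugacy. $\fin$

\vspace{0.2cm}

\noindent{\it Proof of Corollary \ref{torus}.} Add the same constant to $\rho$ and
$\tilde\rho$ to make them positive. By the Liv\v sic theorem, the two suspension flows are
conjugate by a map that induces $h$ on transversals. If this map is a smooth
diffeomorphism, so is $h$. In case (i), the periods are proportional to those of $f$,
because the first Betti number of the suspension is one. So $\rho$ is cohomologous to a
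constant. In case (ii), Lemma \ref{herman} for $f$ or $f^{-1}$ gives the same conclusion.
In case (iii), Lemma \ref{herman} gives $\mu\lambda=1$ on all periodic orbits. The
multipliers are then preserved, and Theorem \ref{lmm} applies. $\fin$

\paragraph{All three cases occur.} For (i), suspend with constant roof two conjugate Anosov
diffeomorphisms of $\T^2$ that have different multipliers.

For (ii), let $X$ and $U$ generate the geodesic flow and the unstable horocycle flow of a
closed hyperbolic surface, and let $k$ be a small smooth function. The flow of $X+kU$ is
Anosov and has the horocycles as strong unstable leaves. It moves them exactly as the
geodesic flow does. The two flows thus have the same periods and are conjugate. If $k=0$
and $Uk>0$ along some closed geodesic, its unstable multiplier changes, so the conjugacy
is not smooth.

For (iii), take two hyperbolic structures on a closed surface, with different length
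functions $\ell_1,\ell_2$. Ghys \cite{Gh92} constructs an Anosov flow with smooth weak
foliations, orbit equivalent to the geodesic flow, whose multipliers are
$\mu=e^{\ell_1}$ and $\lambda=e^{-\ell_2}$. The line bundle $N^u\otimes N^{s*}$ is smooth
and uniformly expanded. After a smooth change of time, it is expanded at rate exactly $1$
for a suitable smooth metric. The periods are then $\ell_1+\ell_2$. Exchanging the two
hyperbolic structures gives a second flow with the same periods, and with multipliers
$e^{\ell_2}$ and $e^{-\ell_1}$. By Theorem \ref{livsic} the two flows are conjugate. The
conjugacy exchanges the multipliers as in (iii), so it is not smooth.

\end{document}
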